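\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{claim}[subsubsection]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand\labelenumi{(\roman{enumi})}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
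\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}

\title[Beyond Shokurov's inequality]{Beyond Shokurov's inequality:\\
Boundedness of Fano varieties of bounded complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of the boundedness of Fano varieties in which the
dimension is replaced by the defect in Shokurov's inequality. More
precisely, let $(X,D=\sum d_iD_i)$ be a klt pair such that $X$ is of
Fano type, $K_X+D\equiv0$, $Nd_i\in\ZZ$ and
\begin{center}
$\sum d_i\ge \rk\Cl(X)+\dim(X)-c$.
\end{center}
Then $X$ is the product of projective spaces and a variety $X_0$ with
the following property: the Picard number of $X_0$, the weights of its
Cox ring, and the number and degrees of the relations in this ring are
bounded in terms of $N$ and $c$ only. The same holds if $(X,D)$ is
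$\frac1N$-lc and $-(K_X+D)$ is merely nef.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about varieties which come close to equality in
Shokurov's characterization of toric varieties. Let $X$ be a normal
projective variety and let $D=\sum d_iD_i$, where the $d_i$ are
positive rational numbers and the $D_i$ are nonzero effective Weil
divisors, not necessarily prime. Let $r$ be the rank of the group
generated by the $D_i$ modulo algebraic equivalence. The
\emph{complexity} of this decomposition is
\[
c(X,D):=\dim(X)+r-\sum d_i .
\]
The following statement goes back to a conjecture of Shokurov \cite{Sh}.

\begin{theorem}[{\cite[1.2, 1.3]{BMSZ}}]
\label{BMSZ}
If $(X,D)$ is log canonical and $-(K_X+D)$ is nef, then $c(X,D)\ge0$.
If moreover $c(X,D)<1$, then $X$ is toric.
\end{theorem}

Prokhorov \cite{Pr} had earlier treated numerically trivial plt
threefolds and listed the cases of equality. The klt pairs in his list
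live on $\PP^3$, $\PP^1\times\PP^2$ and $(\PP^1)^3$.

One would like to know what $X$ looks like for an arbitrary value of
the complexity. Structural results are available for small values; see
\cite{BMSZ}, \cite{EF}, \cite{ELY} and, for the related nef
complexity, \cite{E+}, \cite{Wa}. For arbitrary values, Moraga
\cite{Mo} recently showed that the complexity can replace the dimension
in the boundedness of complements, and that it controls the degree of
irrationality and the Jordan constant of the fundamental group. We show
that it can replace the dimension in the boundedness of the varieties
themselves, that is, in the theorems of Birkar \cite{Bi2} and Hacon--Xu
\cite{HX}.

As the dimension is not bounded, we have to say what boundedness means.
The appropriate notion is the one familiar from Stillman's conjecture
\cite{AH}: everything is bounded except the number of variables.

\begin{definition}
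A normal projective variety $X$ has \emph{size at most $M$} if there
are an isomorphism $\Cl(X)\simeq\ZZ^\rho\oplus T$ with $\rho\le M$,
$|T|\le M$, and a homogeneous presentation of the Cox ring
\[
R(X)\simeq\CC[z_1,\dots,z_s]/(g_1,\dots,g_q)
\]
such that $q\le M$, each $g_i$ has ordinary degree at most $M$, and the
class of each $z_i$ lies in $[-M,M]^\rho\times T$.
\end{definition}

In each fixed dimension the varieties of size at most $M$ form a
bounded family. On the other hand, cubic hypersurfaces of all
dimensions with class group $\ZZ\cdot\OOO(1)$ have size at most $3$.
Here is the main result.

\begin{theorem}
\label{main}
For all positive integers $N$ and $c$ there is a number $M=M(N,c)$ with
the following property. Let $X$ be a variety of Fano type over $\CC$,
of any dimension, and let $D=\sum d_iD_i$ satisfy $Nd_i\in\ZZ$ and
$c(X,D)\le c$. Assume that either
\begin{enumerate}
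\item[(a)] $(X,D)$ is $\frac1N$-lc and $-(K_X+D)$ is nef, or
\item[(b)] $(X,D)$ is klt and $K_X+D\equiv0$.
\end{enumerate}
Then
\[
X\simeq X_0\times\PP^{n_1}\times\dots\times\PP^{n_k},\qquad k\ge0,
\]
where $X_0$ has size at most $M$.
\end{theorem}

For $D=0$ the complexity is the dimension, and case (a) is the
Borisov--Alexeev--Borisov conjecture proved in \cite{Bi2}. We use that
theorem and do not reprove it. Theorem~\ref{main} fails for plt pairs,
and it fails for coefficients in a DCC set; see the concluding remarks.

Several bounds which usually depend on the dimension now become
independent of it. We also get a statement of Hartshorne type.

\begin{corollary}
\label{cor}
There is a positive integer $M'=M'(N,c)$ such that the following hold
in the situation of Theorem~\ref{main}.
\begin{enumerate}
\item If $L$ is a $\QQ$-Cartier Weil divisor on $X$, then $M'L$ is
Cartier. It is base point free if $L$ is nef, and very ample if $L$ is
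ample.
\item If $\Spec R(X)$ is nonsingular, or just a local complete
intersection, in codimension $M'$, then $R(X)$ is a complete
intersection.
\end{enumerate}
\end{corollary}

As in \cite{BMSZ} and \cite{Mo}, we work on $\Spec R(X)$. Those papers
cut it by general hypersurfaces through the vertex, which destroys the
grading. The main new point is that one can cut by \emph{homogeneous}
elements: the sums of the coefficients of $D$ over numerical classes
are close to integers, with total error at most $3c$
(Lemma~\ref{weights}). The factors $\PP^{n_i}$ come from the empty
intersections of the resulting divisors. After these are removed,
$R(X)$ is a flat deformation of a ring from a bounded family.

\section{Preliminaries}
\subsection*{Notation}
We work over $\CC$ and follow the terminology of \cite{Ko}. The log
discrepancy of a divisor $E$ over $X$ is $A(E,X,B)$. A pair is
\emph{$\ep$-lc} if $A(E,X,B)\ge\ep$ for all $E$, exceptional or not.
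An \emph{lc place} is a divisor with $A(E,X,B)=0$. A \emph{Calabi--Yau
pair} is a projective lc pair with $K_X+B\sim_\QQ0$. A variety is of
\emph{Fano type} if it carries a klt Calabi--Yau pair with big
boundary. This property passes to small $\QQ$-factorializations,
birational contractions and finite covers \'etale in codimension one.

A $\QQ$-factorial variety of Fano type is a Mori dream space
\cite{BCHM}. In particular, one can run the MMP for any divisor, nef
divisors are semiample, and the cone $\Eff(X)\subset\Cl(X)_\QQ$ of
effective $\QQ$-divisors is polyhedral and strictly convex. The
\emph{numerical class} of a divisor is its image in $\Cl(X)_\QQ$. We
put $x_+:=\max(x,0)$.

Let $X$ be of Fano type. Its Cox ring
$R=R(X)=\bigoplus_{\gamma\in\Cl(X)}R_\gamma$, where
$R_\gamma=H^0(X,\gamma)$, is a finitely generated normal domain (see
\cite{ADHL}). For a numerical class $\alpha$, we write $R_\alpha$ for
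the sum of the $R_\gamma$ with $\gamma$ over $\alpha$. Put
$Z:=\Spec R$, and let $o\in Z$ be the vertex and $\mm$ its ideal.
Outside a subset of codimension at least two, $Z$ is a torsor over
$X_{\reg}$ under $G:=\Spec\CC[\Cl(X)]$. If $X$ is $\QQ$-factorial, it
is the geometric quotient of an open subset of $Z$, with finite
stabilizers. The pull-back of a divisor $B$ to $Z$ is denoted by $B_Z$.

The next two lemmas collect facts which are essentially known.

\begin{lemma}
\label{cox}
Let $(X,B)$ be a Calabi--Yau pair with $X$ of Fano type.
\begin{enumerate}
\item $Z$ is Gorenstein and klt, and $(Z,B_Z)$ is lc.
\item Let $B\ge H_1+\dots+H_m$, where the $H_j$ are nonzero effective
Weil divisors with equations $x_j\in R$. Then $x_1,\dots,x_m$ is a
regular sequence and $R/(x_1,\dots,x_m)$ is reduced.
\item The restriction to $\CC(X)$ of an lc place of $(Z,B_Z)$ is either
trivial or a multiple of an lc place of $(X,B)$.
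\end{enumerate}
\end{lemma}

\begin{proof}
For (i) see \cite{GOST}, \cite{Br} and \cite[2.56]{ELY}. By
\cite[18.22]{Ut} and \cite[2.4.3]{BMSZ}, every component of
$\{x_1=\dots=x_m=0\}$ has codimension $m$, and the $x_j$ are regular
parameters at its generic point. Since $Z$ is Cohen--Macaulay, (ii)
follows.

For (iii), choose homogeneous $f_1,\dots,f_\rho\in R$ whose degrees are
a basis of $\Cl(X)_\QQ$. They define a generically finite map
$Z\dasharrow X\times(\PP^1)^\rho$. Give the target the sum of $B$ and
the toric boundary. The form $\bigwedge df_i/f_i$ generates the
relative canonical sheaf of the torsor, so this map is crepant. Hence
an lc place of $(Z,B_Z)$ restricts to an lc place of the product. On a
product log resolution the latter is a monomial valuation in the
components of coefficient one. This gives (iii).
\end{proof}

Let $\WWW(d,\ep)$ be the class of varieties of dimension at most $d$
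which carry an $\ep$-lc Calabi--Yau pair with big boundary.

\begin{lemma}[cf. {\cite{Bi2}, \cite{HX}}]
\label{bab}
Fix $d$ and $\ep>0$. Up to isomorphism, there are only finitely many
triples $(\Cl(W),K_W,\gamma\mapsto h^0(W,\gamma))$ with
$W\in\WWW(d,\ep)$. The ring $R(W)$ has a homogeneous presentation for
which there are only finitely many possible lists of degrees of
generators and relations.
\end{lemma}

\begin{proof}
We may assume that $W$ is $\QQ$-factorial. The $(-K_W)$-MMP leads to an
$\ep$-lc weak Fano variety $W'$. Such varieties are bounded
\cite[1.1]{Bi2}. By \cite[2.24]{Bi1} and effective base point freeness,
$|-nK_{W'}|$ is free for a bounded $n\ge2$. The crepant pull-back of
$\frac1n$ times a general member is a klt Calabi--Yau pair $(W,B)$ with
$nB$ integral. These pairs form a bounded family \cite[1.3]{HX}.

By Noetherian induction it is enough to treat the general members of a
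family $(W_t,B_t)$ over an irreducible base in which our pairs are
dense. Generically finite base changes are allowed. Take a simultaneous
log resolution. Its fibers have $H^1(\OOO)=H^2(\OOO)=0$, so their
Picard groups are identified with that of the geometric generic fiber.
Dividing by the exceptional divisors, we identify $\Cl(W_t)$ with
$\Cl(W_{\bar\eta})$. It follows that $(W_{\bar\eta},B_{\bar\eta})$ is a
klt Calabi--Yau pair. Its boundary is big, by the invariance of log
canonical volumes \cite[1.8]{HMX1} applied to a slightly larger
multiple of $B$.

So $R(W_{\bar\eta})$ is finitely generated. Spread out a presentation
to a flat family of graded rings $R_t$. For general $t$ the variety
$\Spec R_t$ is normal, and outside a subset of codimension at least two
it is the universal torsor over $(W_t)_{\reg}$. Hence $R_t=R(W_t)$.
\end{proof}

It is convenient to replace most of $D$ by linear systems.

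\begin{definition}
Let $N$ be even, and let $X$ be $\QQ$-factorial of Fano type. An
\emph{$N$-system} on $X$ consists of a $\QQ$-divisor $\Delta\ge0$ and a
finite family of nonempty linear systems $\HHH_j\subset|\delta_j|$,
$j\in J$, with $0\ne\delta_j\in\Cl(X)$, such that
\begin{enumerate}
\item $K_X+\Delta+\sum\delta_j\sim_\QQ0$;
\item $a(E):=A(E,X,\Delta)-\sum_j\min_{H\in\HHH_j}\ord_E(H)>0$ for all
$E$ over $X$;
\item either $a(E)\ge\frac1N$ for all $E$, or $N\Delta$ is integral.
\end{enumerate}
Its \emph{rank} $r$ is the rank of the group generated by the
$\delta_j$, and its \emph{complexity} is $\dim(X)+r-|J|$.
\end{definition}

By (ii), the $\HHH_j$ have no fixed components. We always denote by
$H_j\in\HHH_j$ general members and by $x_j\in R$ their equations, and
we put $H_I:=\bigcap_{j\in I}H_j$. On a log resolution $f\colon X'\to X$
which frees all the $\HHH_j$ we have
\[
f^*\Bigl(K_X+\Delta+\sum H_j\Bigr)=K_{X'}+\Delta'+\sum H_j',
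\]
where the $H_j'$ are general members of free systems and $\Delta'$ has
coefficients $1-a(E)$. Thus $(X,\Delta+\sum H_j)$ is dlt. By
\cite[4.16]{Ko}, each $H_I$ is the image of $\bigcap_{j\in I}H_j'$ and
is a disjoint union of normal varieties of codimension $|I|$. None of
them lies in a proper closed subset fixed in advance.

Each of the following operations gives again an $N$-system:
\begin{itemize}
\item replacing $\HHH_j$ by the complete system $|\delta_j|$;
\item \emph{absorbing} an index $j$, that is, removing it from $J$ and
adding to $\Delta$ half the sum of two general members of $\HHH_j$;
\item pushing forward by a birational contraction to a $\QQ$-factorial
variety;
\item pulling back to a small $\QQ$-factorialization of a finite cover
\'etale in codimension one.
\end{itemize}
The second is seen on $X'$. The last two follow because $a(E)$ is the
largest log discrepancy of $E$ for the numerically trivial pairs
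obtained by choosing a member of each $\HHH_j$.

Theorem~\ref{main} will be deduced in \ref{deduction} from the
following statement.

\begin{proposition}
\label{prop}
Let $X$ carry an $N$-system of rank $r$ and complexity at most $c$.
Then $X\simeq X_0\times\PP^{n_1}\times\dots\times\PP^{n_k}$, where
$k\le r$ and the size of $X_0$ is bounded in terms of $N$ and $c$.
\end{proposition}

\section{Lemmas}
In the first two lemmas $X$ is of Fano type and $(X,B)$ is a
Calabi--Yau pair with $B\ge D=\sum d_iD_i$. Let $f_i\in R$ be an
equation of $D_i$, and put $w:=\sum d_i$.

Choose an integral linear form $\lambda$ on $\Cl(X)$ which is positive
on $\Eff(X)\setminus0$ and separates the numerical classes of the
$D_i$. Order these classes by $\lambda$. For such a class $\alpha$, let
$w_\alpha$ be the sum of the $d_i$ with $D_i$ of class $\alpha$. Let
$t_\alpha$ be the transcendence degree of
$\CC(R_\beta:\beta\le\alpha)$ over $\CC(R_\beta:\beta<\alpha)$, where
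$\beta$ also runs over the classes of the $D_i$. Put
$t:=\sum t_\alpha$.

\begin{lemma}
\label{weights}
We have $t-w\le c(X,D)$ and
\[
\sum_\alpha(w_\alpha-t_\alpha)_+\le t-w,\qquad
\sum_\alpha(t_\alpha-w_\alpha)_+\le2(t-w).
\]
In particular, $\sum|w_\alpha-t_\alpha|\le3c(X,D)$.
\end{lemma}

\begin{proof}
Choose $r$ of the $f_i$ with linearly independent degrees. Every
$R_\alpha$ is algebraic over the field which they generate over
$\CC(X)$. So $t\le\dim(X)+r$, which is the first assertion.

Choose a transcendence basis $y_1,\dots,y_t$ adapted to our tower of
fields, with $t_\alpha$ elements in $R_\alpha$. Let $p\in Z$ be
general. Near $p$ the $y_j$ are part of a coordinate system, and $f_i$
is an analytic function of those $y_j$ with
$\lambda(y_j)\le\lambda(f_i)$. Put
$a_{ij}:=(\partial f_i/\partial y_j)(p)$.

The form $\lambda$ defines a $\CC^*$-action on $Z$, and $p_s:=s\cdot p$
tends to $o$ as $s\to0$. At $p_s$ the above derivative equals
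$s^{\lambda(f_i)-\lambda(y_j)}a_{ij}$. Consider
\[
f_{i,s}:=f_i-f_i(p_s)-\sum_{\lambda(y_j)<\lambda(f_i)}
s^{\lambda(f_i)-\lambda(y_j)}a_{ij}\bigl(y_j-y_j(p_s)\bigr).
\]
This is polynomial in $s$, and $f_{i,0}=f_i$. By Lemma~\ref{cox}(i) and
inversion of adjunction \cite{Ka}, the pair
$(Z,\sum d_i\dv f_{i,s})$ is lc at $p_s$ for general $s$.

Near $p_s$, the function $f_{i,s}$ is a power series in the
$y_j-y_j(p_s)$ without constant term. Its linear part involves only
those $y_j$ which have the same numerical class as $f_i$. Let $I$ be a
set of classes. Give $y_j-y_j(p_s)$ weight $2$ if its class is in $I$,
and weight $1$ otherwise. The resulting monomial valuation has log
discrepancy $t+\sum_It_\alpha$. Its value on $f_{i,s}$ is at least $1$,
and at least $2$ if the class of $D_i$ is in $I$. Therefore
\[
w+\sum_{\alpha\in I}w_\alpha\le t+\sum_{\alpha\in I}t_\alpha .
\]
Taking $I=\{\alpha:w_\alpha>t_\alpha\}$ bounds the first sum. The
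second sum exceeds the first by $t-w$.
\end{proof}

The following variant will be used to handle torsion in $\Cl(X)$.

\begin{lemma}
\label{variant}
Let $U\subset\mm/\mm^2$ be a graded subspace which contains the images
of the $f_i$, $i\in I$. Then $\sum_{i\in I}d_i\le\dim U+\dim Z-w$.
\end{lemma}

\begin{proof}
Choose minimal homogeneous generators $z=(z_1,z_2,\dots)$ of $R$ such
that the first $u$ of them give a basis of $U$. Write $f_i=F_i(z)$. For
$i\in I$, the linear part of $F_i$ involves only $z_1,\dots,z_u$. Argue
as above with $f_{i,s}:=F_i(z-z(p_s))$. Choose coordinates at $p_s$
such that the differentials of at most $u$ of them have the same span
as $dz_1,\dots,dz_u$. Give these weight $2$ and all the others weight
$1$. We get $w+\sum_Id_i\le\dim Z+u$.
\end{proof}

In the next three lemmas we fix an $N$-system of rank $r$ and
complexity at most $c$, with all $\HHH_j$ complete. Let $p\in X$ be
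general. Let $U_j\subset T_p^*X$ be the nonzero space spanned by the
differentials of ratios of elements of $R_{\delta_j}$, and choose
general vectors $u_j\in U_j$. We call $I\subset J$ \emph{independent}
if the $u_j$, $j\in I$, are linearly independent.

Fix a maximal independent set $J'\subset J$. For each $j\notin J'$
there is a unique minimal dependent subset of $J'\cup\{j\}$. We call
these subsets the \emph{circuits} and denote their number by
$\nu:=|J|-|J'|$. For a circuit $C$, let $U_C$ be the span of the $u_j$,
$j\in C$. It has dimension $|C|-1$. It contains $U_j$ for all $j\in C$,
because a general vector of $U_j$ lies in the span of the other $u_i$,
$i\in C$.

\begin{lemma}
\label{circuits}
\begin{enumerate}
\item $H_I\ne\emptyset$ if and only if $I$ is independent.
\item The circuits are pairwise disjoint, and the sum of the $U_C$ is
direct.
\item If $j$ lies in a circuit, then $\delta_j$ is not in the
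$\QQ$-span of the classes from the other circuits. Consequently
$r-c\le\nu\le r$ and $\dim(X)-|J'|\le c$.
\item Let $I$ be a union of circuits. Let $L_I$ be the field generated
by the $R_\alpha$, where $\alpha$ runs over the numerical classes of
the $\delta_j$, $j\in I$. Then $L_I$ has a transcendence basis made of
homogeneous elements whose degrees are a basis of the span of these
classes, and of functions $h\in\CC(X)$ with
$d_ph\in\bigoplus_{C\subset I}U_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On the resolution $X'$, the variety of tuples
$(q,(H_j')_{j\in I})$ with $q\in\bigcap H_j'$ is smooth and
irreducible. It dominates $\prod_{j\in I}\HHH_j$ if and only if, for a
general tuple, the $H_j'$ are transversal at $q$. Their conormal
vectors are general vectors of the spaces $U_j$.

(ii) Suppose that $i\in J'$ lies in two circuits. Put
$I:=J'\setminus\{i\}$. Then at least three vectors $u_j$ lie outside
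the span of the vectors indexed by $I$. Let $W$ be the component
through $p$ of a general $H_I\ni p$. For each such $j$ the system
$\HHH_j$ is nonconstant on $W$, so $H_j\cap W\ne\emptyset$. By (i),
these divisors of $W$ are pairwise disjoint, and the other $H_j$ with
$j\notin I$ miss $W$. So adjunction gives a plt Calabi--Yau pair on $W$
whose reduced boundary has at least three connected components. This
contradicts \cite[4.37]{Ko}. Hence the circuits are disjoint, and the
$U_C$ are spanned by disjoint parts of the basis indexed by $J'$.

For (iii) and (iv), let $I$ be a union of circuits. Let $F_I$ be the
closure of the component through $p$ of the fiber of the map defined by
all the $\HHH_j$, $j\in I$. Its conormal space at $p$ is
$\bigoplus_{C\subset I}U_C$. Remove from $I$ one arbitrary element of
each circuit, and call the result $I'$. The component through $p$ of a
general $H_{I'}\ni p$ has this same conormal space at its general
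points, so it equals $F_I$. By (i), $F_I$ misses a general $H_j$ for
each removed index $j$. Hence $\delta_j|_{F_I}\equiv0$ for all
$j\in I$.

(iii) Let $I$ be the union of the circuits not containing $j$. By (ii),
$\HHH_j$ is nonconstant on $F_I$, so $\delta_j|_{F_I}\not\equiv0$. This
proves the first assertion and gives $\nu\le r$. The other inequalities
follow from
\[
0\le\dim(X)-|J'|=\dim(X)-|J|+\nu\le c-r+\nu .
\]

(iv) Among homogeneous generators of the $R_\alpha$ choose some whose
degrees are a basis of the span. Then $L_I$ is algebraic over the field
generated by them and by finitely many Laurent monomials $h$ of degree
zero in the generators. The divisor of a generator is effective,
numerically trivial on $F_I$, and does not contain $F_I$. So it misses
$F_I$. Therefore each $h$ is constant on $F_I$. Finally, homogeneous
elements with linearly independent degrees are algebraically
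independent over $\CC(X)$.
\end{proof}

\begin{lemma}
\label{equal}
If $r>3c$, then there is a circuit $C$ such that the $\delta_j$,
$j\in C$, all have the same numerical class.
\end{lemma}

\begin{proof}
Let $I$ be the union of all circuits, and apply Lemma~\ref{weights} to
$\sum_{j\in I}H_j$. By Lemma~\ref{circuits}(iv), $t\le r+|I|-\nu$. So
$t-w\le r-\nu\le c$, and $\sum(t_\alpha-w_\alpha)_+\le2c$.

Let $C$ be a circuit in which two different numerical classes occur,
and let $\alpha$ be the smallest class in $C$. By
Lemma~\ref{circuits}(iii), $\alpha$ occurs in no other circuit. So the
$w_\alpha$ indices of class $\alpha$ form a proper, hence independent,
subset of $C$. Thus there are $w_\alpha$ rational functions on $X$,
each a ratio of elements of $R_\alpha$, whose differentials are
independent vectors of $U_C$.

By Lemma~\ref{circuits}(ii)--(iv), these functions together with one
nonzero homogeneous element of $R_\alpha$ are algebraically independent
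over $L_{I\setminus C}$. This field contains $R_\beta$ for all
$\beta<\alpha$. Hence $t_\alpha\ge w_\alpha+1$. So there are at most
$2c$ such circuits, whereas $\nu\ge r-c>2c$.
\end{proof}

The next lemma is close in spirit to the isotriviality results of Ambro
\cite{Am}. We give a direct proof.

\begin{lemma}
\label{split}
Let $C$ be a circuit with $k+1$ elements whose classes are numerically
equal. Then $X\simeq X_1\times\PP^k$, and $\delta_j$ is the pull-back
of $\OOO_{\PP^k}(1)$ for $j\in C$. The divisor $\Delta$ and the systems
$\HHH_j$, $j\notin C$, are pulled back from an $N$-system on $X_1$ of
rank $r-1$ and of the same complexity.
\end{lemma}

\begin{proof}
Let $\alpha$ be the common numerical class. Put $x:=(x_j)_{j\in C}$ and
$S:=R/(x)$. By Lemma~\ref{cox}(ii), $S$ is reduced, and $R$ is a free
$\CC[x]$-module whose basis lifts a homogeneous basis of $S$. Let $V$
be a component of $\Spec S$, and let $v$ be the order of vanishing
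along $V$. It is an lc place of $(Z,\Delta_Z+\sum_{j\in J}\dv x_j)$. We
have $v(x_j)=1$ for $j\in C$. Log canonicity forces $v(\Delta_Z)=0$ and
$v(x_j)=0$ for $j\notin C$.

Let $j\in C$ and $0\ne y\in R_{\delta_j}$. By
Lemma~\ref{circuits}(iv), $L_C$ has transcendence degree at most $k+1$.
So there is a nontrivial relation $\sum_ay^aP_{e-a}(x)=0$, where $P_i$
is a form of degree $i$. A nonzero term has value $av(y)+e-a$, and two
terms must have equal values. Hence $v(y)=1$. We conclude that for
every $j\in J$ the minimum of $v$ on $R_{\delta_j}$ is attained at
$x_j$.

Suppose that $v$ is nontrivial on $\CC(X)$. By Lemma~\ref{cox}(iii), it
restricts to a multiple of an lc place $E$ of $(X,\Delta+\sum H_j)$. By
what we have just shown, each $H_j$ minimizes $\ord_E$ on $\HHH_j$.
Then $a(E)=0$, a contradiction. So $v$ is trivial on $\CC(X)$. This
means that $v(f)=\var_V(\deg f)$ for all homogeneous $f\ne0$, where
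$\var_V\colon\Cl(X)\to\ZZ$ is linear. The form $\var_V$ is nonnegative
on $\Eff(X)$, and $\var_V(\alpha)=1$. If $S_\gamma\ne0$, then
$\var_V(\gamma)=0$ for some $V$, since $S$ is reduced. Thus
\begin{equation}
\tag{$*$}
S_\gamma\ne0\ \Longrightarrow\ \gamma\in\Eff(X)\ \text{ and }\
\gamma-\eta\alpha\notin\Eff(X)\ \text{ for all }\eta>0 .
\end{equation}

By $(*)$, the only elements of $S$ with numerical degree proportional
to $\alpha$ are the constants. So for $j\in C$ the space $R_{\delta_j}$
is spanned by the $x_i$ with $i\in C$ and $\delta_i=\delta_j$. The
number of these indices exceeds $\dim U_j$, so they form a dependent
set, which must be $C$. Hence all the $\delta_j$, $j\in C$, are equal
to one class $\delta$.

Let $A$ be very ample, and let $e>0$ be the largest number with
$A_1:=A-e\delta\in\Eff(X)$. By $(*)$ and the freeness of $R$, the
number $e$ is an integer and multiplication gives isomorphisms
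\[
R_{qA_1}\otimes\CC[x]_{qe}\simeq R_{qA},\qquad q\ge0 .
\]
So $X\simeq X_1\times\PP^k$, where
$X_1=\operatorname{Proj}\bigoplus R_{qA_1}$ and the second projection
is given by $|\delta|$. In particular,
$\Cl(X)=\Cl(X_1)\oplus\ZZ\delta$.

Choose $V$ with $\var_V(A_1)=0$. As $A_1$ is ample on $X_1$, the form
$\var_V$ vanishes on $\Cl(X_1)$, so $\Cl(X_1)$ is its kernel. Hence the
components of $\Delta$ and the systems $\HHH_j$, $j\notin C$, come from
$X_1$. They form an $N$-system, because $a(E\times\PP^k)=a(E)$. The
dimension, the rank and $|J|$ drop by $k$, $1$ and $k+1$,
respectively.
\end{proof}

\begin{lemma}
\label{section}
Consider an $N$-system such that $\Delta$ is big and $Y:=H_J$ is
nonempty of dimension at most $d$. There are $\ep>0$ and positive
integers $l$, $b$, depending only on $N$ and $d$, such that
\begin{enumerate}
\item $Y$ is irreducible and $Y\in\WWW(d,\ep)$;
\item for each $j$ the class $l\delta_j|_Y$ is integral, and both
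$\delta_j|_Y$ and $-bK_Y-\delta_j|_Y$ lie in $\Eff(Y)$;
\item the torsion subgroup of $\Cl(X)$ has order at most $b$.
\end{enumerate}
In particular, the number of different numerical classes among the
$\delta_j|_Y$ is bounded in terms of $N$ and $d$.
\end{lemma}

\begin{proof}
(i) Write $\Delta\sim_\QQ A+E$ with $A$ ample and $E\ge0$, before
choosing the $H_j$. For small $\eta>0$, replacing $\Delta$ by
$(1-\eta)\Delta+\eta E$ keeps the pair dlt with the same lc centers and
makes it log Fano. Cut by the $H_j$ one at a time, absorbing the later
ones. At each step the Connectedness Lemma \cite[17.4]{Ut} shows that
the intersection is connected. So $Y$ is irreducible.

Adjunction gives a klt Calabi--Yau pair $(Y,\Delta_Y)$ with
$\Delta_Y\ge\Delta|_Y$. The divisor $\Delta|_Y$ is big, since
$Y\not\subset\operatorname{Supp}E$. If $a\ge\frac1N$, then
$(Y,\Delta_Y)$ is $\frac1N$-lc, as one sees on the resolution $X'$. If
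$N\Delta$ is integral, then the coefficients of $\Delta_Y$ have the
form $1-\frac i{Nm}$ with $0\le i\le N$ and $m\ge1$, because this form
is preserved by adjunction. These numbers satisfy the DCC. So
$(Y,\Delta_Y)$ is $\ep$-lc by the global ACC \cite{HMX2}; see
\cite[2.48]{Bi1}. We choose $\ep$ so that it also works in dimension
$d+1$.

(ii) Let $L$ be a Weil divisor on $X$ and $P\subset Y$ a prime divisor.
Let $m$ be the Cartier index of $L$ at a general point of $P$, and take
the index one cover there. The pulled back pair is dlt, and the
preimage of $Y$ is a union of minimal lc centers, so it is normal. The
cover is \'etale over the generic point of $Y$ and totally ramified
over $P$. As the different upstairs is effective,
$mA(P,Y,\Delta_Y)\le1$. Hence $m\le1/\ep$, and $lL|_Y$ is integral for
$l:=\lfloor1/\ep\rfloor!$.

By Lemma~\ref{bab} there is a rational $\tau>0$ such that
$B+\tau K_W\in\Eff(W)$ for every $W\in\WWW(d+1,\ep)$ and every big
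integral divisor $B$ on $W$. Indeed, the primitive integral forms
defining the facets of $\Eff(W)$ are at least $1$ on $B$ and are
bounded on $-K_W$.

Put $\Lambda:=-K_X-\sum\delta_i$. This is an integral class, and
$\Lambda\sim_\QQ\Delta$. After absorbing $j$, the preceding arguments
apply to $Y_j:=H_{J\setminus\{j\}}$. We have $Y=H_j|_{Y_j}$, and
$-K_{Y_j}-Y\in\Eff(Y_j)$ by adjunction. Therefore
\[
l\Lambda|_{Y_j}\sim_\QQ\tau'Y+E',\qquad\tau'\ge\tau,
\]
where $E'$ is effective and does not contain $Y$. Restrict this to $Y$.
The classes $\delta_j|_Y$ and $-K_Y-\Lambda|_Y$ are effective, so
$-(l/\tau)K_Y-\delta_j|_Y\in\Eff(Y)$. This proves (ii). The last
assertion of the lemma follows from (ii) and Lemma~\ref{bab}.

(iii) The torsion subgroup $T$ defines a cover $X^\sharp\to X$ of
degree $|T|$, \'etale in codimension one. Apply (i) to the pulled back
system. We get an irreducible $Y^\sharp\in\WWW(d,\ep)$ of degree $|T|$
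over $Y$. If $Y$ is a point, then $|T|=1$. Otherwise
\[
\vol(-K_{Y^\sharp})\ge\vol(\Lambda|_{Y^\sharp})=|T|\vol(\Lambda|_Y)
\ge|T|\,(\tau/l)^{\dim Y}\vol(-K_Y).
\]
By Lemma~\ref{bab}, the two anticanonical volumes lie in a finite set
of positive numbers.
\end{proof}

\section{Proof of Theorem \ref{main}}
We first prove Proposition~\ref{prop}. The word \emph{bounded} now
means bounded in terms of $N$ and $c$. We may assume that all the
$\HHH_j$ are complete.

\subsection{Removing projective spaces}
As long as the rank exceeds $3c$, Lemmas~\ref{equal} and \ref{split}
split off a projective space and lower the rank by one. So we may
assume that $r\le3c$, and we must show that $X$ has bounded size.

Absorb the indices outside $J'$. By Lemma~\ref{circuits}, now
$H_J\ne\emptyset$ and $\dim H_J\le c$. By Carath\'eodory's theorem,
$\sum\delta_j$ is a nonnegative combination of at most $r$ of the
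$\delta_j$. Absorb these too. Since $-K_X$ is big, the new $\Delta$ is
big. Moreover, $\dim H_J\le4c$.

\subsection{The number of classes}
We show that the number of different $\delta_j$ is bounded. By
Lemma~\ref{section}(iii), it is enough to count numerical classes.

Choose $J_1\subset J$ indexing a basis of the span of all the
$\delta_j$. Then choose $J_2\subset J\setminus J_1$ indexing a basis of
the span of the remaining ones. Put $I:=J\setminus(J_1\cup J_2)$, so
that $\dim H_I\le10c$. For a birational contraction $X\dasharrow X_1$
with $X_1$ $\QQ$-factorial, let $Y_1\subset X_1$ be the intersection of
the transforms of the $H_j$, $j\in I$. It is nonempty and has the same
dimension as $H_I$. There are only finitely many such contractions, so
we can take the $H_j$ general for all of them.

\begin{claim}
For every nonzero $\gamma\in\Cl(X)_\QQ$ there is a contraction
$X\dasharrow X_1$ as above such that the transform of $\gamma$ is not
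numerically trivial on $Y_1$.
\end{claim}

\begin{proof}
Changing the sign, we may assume that $\gamma\notin\Eff(X)$. The
$\gamma$-MMP ends with an extremal contraction of fiber type
$\psi\colon X_1\to W$, on whose curves $\gamma$ is negative. Let $F$ be
a general fiber. Call $j\in J$ \emph{horizontal} if the transform of
$H_j$ is $\psi$-ample. If $j$ is not horizontal, then this transform is
$\psi$-numerically trivial, so it is a union of fibers.

The horizontal divisors have proportional restrictions to $F$. By
Theorem~\ref{BMSZ} applied to $F$, there are at most $\dim(F)+1$ of
them. If $I$ contains a horizontal index, then so do both $J_1$ and
$J_2$. So in any case $I$ contains at most $\dim(F)-1$ horizontal
indices. Therefore the fiber of $\psi$ through a point of $Y_1$ meets
$Y_1$ in a set of positive dimension. This set contains a
$\gamma$-negative curve.
\end{proof}

By the claim, there are at most $r$ models such that the restrictions
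to the corresponding varieties $Y_1$ are jointly injective on the span
of the $\delta_j$. On each model, apply Lemma~\ref{section} with
$J_1\cup J_2$ absorbed. It shows that the $\delta_j$, $j\in I$, have a
bounded number of different restrictions. So the number of classes is
bounded.

\subsection{The Cox ring}
Absorb two indices from each class, or one if there is only one. We
keep the letter $J$ for the remaining set. The dimension of $H_J$ is
still bounded.

For $z\in Z$, let $J(z)$ be the set of $j\in J$ such that all of
$R_{\delta_j}$ vanishes at $z$. Apply Lemma~\ref{cox}(ii) to the system
as it was before the last absorption. It shows that for $I\ne\emptyset$
the locus $\{z:J(z)=I\}$ has codimension at least $|I|+2$. Put
$\mathbb A:=\prod_{j\in J}R_{\delta_j}$ and
\[
\mathcal V:=\{(z,x)\in Z\times\mathbb A: x_j(z)=0\text{ for all }j\}.
\]
Let $X^\circ$ be the complement in $X_{\reg}$ of the base loci of the
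$\HHH_j$, and let $Z^\circ\subset Z$ be the torsor over it. Over
$Z^\circ$ the scheme $\mathcal V$ is a vector bundle. The fiber over an
arbitrary $z$ has codimension $|J|-|J(z)|$ in $\mathbb A$. So the rest
of $\mathcal V$ has codimension at least two.

Let $\Bbbk:=\CC(\mathbb A)$, and take $(x_j)$ to be the generic point
of $\mathbb A$. We work over $\bar\Bbbk$, which is isomorphic to $\CC$.
Put
\[
S:=(R\otimes\bar\Bbbk)/(x_j:j\in J),\qquad Y:=H_J,\qquad
Y^\circ:=Y\cap X^\circ .
\]
By the above, outside a subset of codimension at least two, $\Spec S$
is smooth and is a $G$-torsor over $Y^\circ$. It is Cohen--Macaulay,
hence normal. Since $X$ is $\QQ$-factorial, $Y\setminus Y^\circ$ also
has codimension at least two. Therefore
\[
S=\bigoplus_{\gamma\in\Cl(X)}H^0(Y,\gamma|_Y).
\]

The restriction $\Cl(X)\to\Cl(Y)$ is injective: if $\gamma|_Y=0$, then
$S_\gamma$ and $S_{-\gamma}$ are nonzero, so $\gamma$ and $-\gamma$ are
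both effective. Let $\Gamma$ be its image. Then $S$ is the Veronese
subring of $R(Y)$ given by $\Gamma$. The universal $Y^\circ$ is a
vector bundle over $X^\circ$, so its Picard group is
$\Pic(X^\circ)=\Cl(X)$. Hence $\Gamma$ contains the class of every
divisor on $Y$ defined over $\Bbbk$.

By Lemma~\ref{section}(i), Lemma~\ref{bab} applies to $Y$. So we may
fix $\Cl(Y)$, $K_Y$, the function $h^0$, and the degrees in a
presentation of $R(Y)$.

\begin{claim}
There are only finitely many possibilities for $\Gamma\subset\Cl(Y)$.
\end{claim}

\begin{proof}
The Galois group of $\Bbbk$ permutes the minimal generators of the
monoid of effective classes on $Y$. These generate $\Cl(Y)$. So there
are finitely many possibilities for its image $\Pi$ in
$\operatorname{Aut}\Cl(Y)$. Clearly $\Gamma\subset\Cl(Y)^\Pi$.

Let $\gamma$ be one of the generators. Over the fixed field of its
stabilizer, $|\gamma|$ descends to a Severi--Brauer variety. This has a
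point of degree $a\le h^0(\gamma)$. The sum of the conjugates of the
corresponding divisor is defined over $\Bbbk$. Its class is $a$ times
the sum of the $\Pi$-orbit of $\gamma$. The orbit sums generate a group
containing $|\Pi|\cdot\Cl(Y)^\Pi$. So $\Gamma$ has bounded index in
$\Cl(Y)^\Pi$.
\end{proof}

Fix $\Gamma$ as well. Write $R(Y)=P/(g_1,\dots,g_q)$, where $P$ is a
fixed graded polynomial ring. Then $S$ is the quotient of the finitely
generated algebra $P_\Gamma$ by the ideal
$\sum g_iP_{\Gamma-\deg g_i}$. Each $P_{\Gamma-\deg g_i}$ is a fixed
finitely generated $P_\Gamma$-module. So $S$ has a presentation with a
bounded number of generators and relations, whose degrees lie in a
fixed finite subset of $\Gamma$.

The ring $R\otimes\bar\Bbbk$ is generated by the $x_j$ and by lifts of
the generators of $S$. Since $(x_j)$ is a regular sequence, its ideal
of relations is generated by lifts of the relations of $S$. By
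Lemma~\ref{section}(ii), the degrees $\delta_j$ also lie in a fixed
finite subset of $\Gamma$. A fixed integral linear form is positive on
the degrees of all generators, so the ordinary degrees of the relations
are bounded. Finally, the degrees in a minimal presentation do not
change under extension of the ground field. Thus $X$ has bounded size,
and Proposition~\ref{prop} is proved.

\subsection{From boundaries to $N$-systems}
\label{deduction}
Let $(X,D)$ be as in Theorem~\ref{main}. We may assume that $N$ is
even. We may also assume that $X$ is $\QQ$-factorial. Indeed, a small
contraction does not change the Cox ring, and a small contraction of
$X_0\times\prod\PP^{n_i}$ is induced by one of $X_0$.

For $\delta\in\Cl(X)$, let $w_\delta\in\frac1N\ZZ$ be the sum of the
$d_i$ with $D_i\in|\delta|$. Take $\lfloor w_\delta\rfloor$ copies of
$|\delta|$ for each $\delta$, and put
\[
\Delta:=A+\sum_\delta\{w_\delta\}G_\delta .
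\]
Here $G_\delta\in|\delta|$ is general, and $A\sim_\QQ-(K_X+D)$ is a
general effective divisor with small coefficients ($A=0$ in case (b)).
We have $\min_{H\in|\delta|}\ord_EH\le\ord_ED_i$ for $D_i\in|\delta|$,
and $\{w_\delta\}\le1-\frac1N$. So, by Bertini's theorem on a
resolution, this is an $N$-system. Its complexity is at most
$c+\sum\{w_\delta\}$. For any integers $t_\delta$ we have
\[
\sum\{w_\delta\}\le N\sum|w_\delta-t_\delta| .
\]
It remains to find integers $t_\delta$ for which the last sum is
bounded. If $\Cl(X)$ has no torsion, Lemma~\ref{weights} provides them.

In general, let $\pi\colon X^\sharp\to X$ be the cover defined by the
torsion subgroup. The pair $(X^\sharp,\pi^*D)$ satisfies the hypotheses
of the theorem. Two divisors $\pi^*D_i$ are linearly equivalent if and
only if the corresponding $D_i$ are numerically equivalent. So, by
Lemma~\ref{weights}, the above construction gives an $N$-system of
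complexity at most $(3N+1)c$ on a $\QQ$-factorialization of $X^\sharp$.
Let $R^\sharp$ be the Cox ring of $X^\sharp$, with homogeneous maximal
ideal $\mathfrak n$. Proposition~\ref{prop} gives a bounded $M_1$ such
that
\[
\rk\Cl(X^\sharp)\le r+M_1,\qquad
\dim\mathfrak n/\mathfrak n^2\le\dim R^\sharp+M_1 .
\]
In particular, $\dim R^\sharp-\sum d_i\le c+M_1$.

Let $\alpha$ be the numerical class of some $D_i$. Then
$H^0(X^\sharp,\pi^*D_i)$ is the direct sum of the spaces
$H^0(X,\delta)$ with $\delta$ over $\alpha$. This is its decomposition
into eigenspaces of the Galois group of $\pi$. Its intersection with
$\mathfrak n^2$ is spanned by the sections whose divisors are not
prime, so this intersection is Galois invariant. Therefore the images
$V_\delta\subset\mathfrak n/\mathfrak n^2$ of the spaces
$H^0(X,\delta)$ are linearly independent.

Put $t_\delta:=\dim V_\delta$ for the classes $\delta$ of the $D_i$.
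Apply Lemma~\ref{variant} on $X^\sharp$ to the sum of the $V_\delta$
with $w_\delta>t_\delta$. We get
\[
\sum(w_\delta-t_\delta)_+\le c+M_1 .
\]
On the other hand, $\sum(t_\delta-w_\delta)\le c+2M_1$. Hence
$\sum|w_\delta-t_\delta|\le3c+4M_1$. This finishes the proof of
Theorem~\ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}
It is enough to treat $X_0$.

(i) Let $\Omega\subset\Cl(X_0)$ be the set of degrees of the variables.
There are finitely many possibilities for $(\Cl(X_0),\Omega)$. So there
is a bounded $e$ with the following property: if a class $L$ is
numerically a nonnegative combination of linearly independent elements
of $\Omega$, then $eL$ is a nonnegative integral combination of them.

Let $L$ be nef and let $p\in X_0$. As $L$ is semiample, some multiple
of $L$ has a monomial section whose divisor misses $p$. By
Carath\'eodory's theorem, some monomial in the same variables has
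degree $eL$. So $eL$ is Cartier and free. Any $\QQ$-Cartier Weil
divisor is a difference of two ample ones, so its $e$-th multiple is
Cartier.

Now let $L$ be ample. The set
$\{a\in\mathbb R_{\ge0}^\Omega:\sum a_\omega\omega\equiv eL\}$ is a
polytope of dimension less than $|\Omega|$, whose vertices are integral
solutions of $\sum a_\omega\omega=eL$. The $m$-th dilation of a lattice
polytope of dimension at most $m$ is normal. So, with $e':=e|\Omega|$,
every monomial of degree $qe'L$ is a product of $q$ monomials of degree
$e'L$. Hence $e'L$ is very ample.

(ii) By \cite[Corollary B]{AH}, the relations $g_i$ lie in a subring
generated by a regular sequence of forms of bounded length. The
polynomial ring is flat over this subring. So the ideal
$\mathfrak a=(g_1,\dots,g_q)$ has a presentation matrix of bounded
size. The locus in $\Spec R(X_0)$ where $\mathfrak a$ needs more than
$\operatorname{ht}\mathfrak a$ generators is defined by minors of this
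matrix. By Krull's theorem it is either empty or of bounded
codimension. If it is empty, then the graded ring $R(X_0)$ is a
complete intersection. \qed

\subsubsection*{Concluding remarks}
In Theorem~\ref{main}(b), klt cannot be replaced by plt. On the surface
$\mathbb F_m$, take the negative section with coefficient $1$, and two
general positive sections and four fibers with coefficient $\frac12$.
This is a plt Calabi--Yau pair of complexity zero, but the weights of
the Cox ring are unbounded. The infinite series in Prokhorov's list
\cite{Pr} arise in the same way.

Unlike the situation in fixed dimension, the bound on the denominators
is also needed. Let $X=\PP(1,1,2,3,\dots,k)$, with coordinates
$z_0,\dots,z_k$, and put
\[
D=\frac{k-1}{2k}\sum_{j=1}^k(H_j+H_j'),
\]
where $H_j,H_j'\in|\OOO(j)|$ are general. Then $-(K_X+D)$ is ample,
$c(X,D)=2$, and the coefficients lie in a DCC set.

We claim that $(X,D)$ is $\frac18$-lc. The systems $|\OOO(j)|$ are
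torus invariant, so it is enough to check toric valuations. Such a
valuation is given by a nonzero vector $(v_0,\dots,v_k)$ with
$\min v_j=0$ and $v_j\equiv\theta\deg z_j\pmod\ZZ$ for some $\theta$.
Its log discrepancy is at least $v_0+\frac1k\sum_{j\ge1}v_j$. If
$\theta$ has denominator $q\ge2$, then $q\le k$, and this is at least
$\frac1k\lfloor\frac kq\rfloor\frac{q-1}2\ge\frac18$. If
$\theta\in\ZZ$, then either $v_0\ge1$, or the center lies outside all
the base loci and the log discrepancy is $\sum v_j\ge1$. So these pairs
are $\frac18$-lc, while the size of $X$ tends to infinity with $k$.

\end{document}
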